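\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\UF}{{\mathrm u}}
\newcommand{\PF}{{\mathrm p}}
\newcommand{\uv}{{\mathbf u}}
\newcommand{\pv}{{\mathbf p}}
\newcommand{\qv}{{\mathbf q}}
\newcommand{\rv}{{\mathbf r}}
\newcommand{\Pv}{{\mathbf P}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\conv}{\operatorname{conv}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\title{Competitive Equilibria in Matching Markets with Non-transferable Utilities in Strongly Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study matching markets in which a buyer's utility for a good is an arbitrary continuous decreasing function of her payment. Alaei, Jain and Malekian characterized the lowest competitive equilibrium of such a market by a recursion over exponentially many submarkets.

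We give a characterization by a polynomially long iteration on the original market, and deduce a strongly polynomial algorithm. With $n$ agents on each side, and oracles for the utility functions and their inverses, the lowest equilibrium can be computed exactly in $\widetilde O(n^6)$ steps deterministically, or in $\widetilde O(n^5)$ expected steps. The best previous algorithm makes polynomially many oracle calls but takes exponential time.

A randomized version applies to buyers who demand bundles, under gross substitutes and the law of aggregate demand. Without the latter condition no finite algorithm exists. As an application, exact envy-free rent division with piecewise linear utilities, previously known to be in $\mathrm{PPAD}\cap\mathrm{PLS}$, is solvable in polynomial time.
\end{abstract}

\section{Introduction}

Taxes, borrowing costs and wealth effects all make the value of a dollar depend on who pays it, and for what. Much of the theory of matching markets survives this loss of quasilinearity. If every buyer wants one good and her utility decreases continuously in her payment, then a competitive equilibrium exists, one equilibrium has the lowest prices, and selecting it is group strategyproof for the buyers \citep{DG85}. The standard algorithms do not survive. There is no welfare maximizing linear program to solve, and an ascending auction may pass through infinitely many demand patterns.

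The main theorem of \citet{AJM} expresses the extreme equilibria of a market through those of the markets with one agent removed. It computes the lowest equilibrium exactly, by evaluating utility functions and their inverses, but it visits exponentially many submarkets. \citet{Aziz} recently showed that polynomially many evaluations suffice. His algorithm chooses them by keeping track of all $n!$ assignments, so it too takes exponential time. To our knowledge, no exact polynomial time algorithm has been given even for explicit piecewise linear utilities.

In this paper we give a strongly polynomial algorithm for arbitrary utilities. Each agent holds a monotone step function instead of a single price or utility, and all agents repeatedly update their functions by a matrix scaling rule. Our results are as follows.

\begin{itemize}
\item After $O(n^2\log^2 n)$ updates, the function of each good has an exponentially large jump located exactly at its lowest equilibrium price. The number of updates does not depend on the utilities.

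\item The jump is large enough to survive rounding. This gives a deterministic algorithm with $\widetilde O(n^6)$ steps and a randomized algorithm with $\widetilde O(n^5)$ expected steps. Both are always correct, and neither does any arithmetic on prices or utilities.

\item If buyers demand bundles and satisfy gross substitutes and the law of aggregate demand, a randomized algorithm finds the exact lowest equilibrium prices in a number of steps polynomial in the numbers of buyers and goods. Under gross substitutes alone, no finite number of oracle calls suffices.

\item Envy-free rent division with piecewise linear utilities can be solved exactly in polynomial time, with or without a prescribed total rent.
\end{itemize}

Our improvement over \citet{Aziz} is in running time, not in the number of oracle calls. His routine makes $O(n^5\log n)$ calls. Our randomized algorithm matches this up to logarithmic factors, and our deterministic algorithm makes about $n$ times as many. We do not know the optimal exponent, and we have not derandomized the algorithm for bundles.

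\paragraph{Roadmap}
Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:idea} explains why the recursion cannot simply be turned into an iteration, and what we do instead. The main results are in Section~\ref{sec:main}. Section~\ref{sec:bundles} treats bundles, and Section~\ref{sec:rent} treats rent division.

\subsection{Related Work}

Existence of equilibria in our model is due to \citet{Q84} and \citet{G84}, and the lattice structure to \citet{DG85}. For quasilinear utilities the lowest equilibrium is found by the Hungarian method, or by the auction of \citet{DGS86}. For piecewise linear utilities, \citet{AG90} and \citet{DHW15} give exact algorithms that are not polynomial in general. \citet{ABR} give a fully polynomial approximation scheme for rent division, place the exact problem in $\mathrm{PPAD}\cap\mathrm{PLS}$, and note that no polynomial algorithm is known for it. The closest work to ours is that of \citet{Aziz}, whose market algorithm comes from a trimming routine for envy-free cake cutting. For bundles, existence goes back to \citet{KC82}, the structure of equilibria without quasilinearity is developed by \citet{Sch}, and \citet{PLW} give fast algorithms in the quasilinear case.

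Several of our tools are borrowed. The update rule is that of \citet{Sink}. \citet{LSW} used approximate scalings to certify perfect matchings. \citet{GKW} run a scaling procedure, with one number per type of agent, for markets with non-transferable utilities and logit noise. Rounding a monotone function to few steps is familiar from approximate counting \citep{GKM}, and \citet{Aziz} similarly rounds requests to a shared grid. Section~\ref{sec:bundles} uses the standard link between order preserving and nonexpansive maps \citep{CT80}, and a noise structure taken from global games \citep{CvD}. We do not use the recent polynomial algorithm for approximate fixed points of finite dimensional $\ell_\infty$ contractions (see \citealp{Fearnley}); our maps act on functions, and plain iteration suffices.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Model}
A market consists of buyers $I$, goods $J$, and a continuous strictly decreasing bijection $\UF_i^j:\R\to\R$ for each buyer $i$ and good $j$. The number $\UF_i^j(x)$ is the utility of $i$ for receiving $j$ and paying $x$. The inverse function is $\PF_i^j$. We assume $|I|=|J|=n\ge2$. This can be arranged by adding agents all of whose pairs have utility $-1-x$, since they are never matched.

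\begin{definition}[Competitive Equilibrium]
Vectors $\uv\ge0$ and $\pv\ge0$ form a competitive equilibrium (CE) if $\uv_i\ge\UF_i^j(\pv^j)$ for all $i,j$, and some matching of \emph{tight} pairs, those for which equality holds, covers every buyer with positive utility and every good with positive price. Such a matching is called \emph{supporting}.
\end{definition}

The prices determine the utilities, through $\uv_i=\max(0,\max_j\UF_i^j(\pv^j))$, and a supporting matching is then found by bipartite matching. So it is enough to compute prices. We use two known facts. The first is from \citet{G84} and \citet{DG85}, and the second is the tightness theorem of \citet{AJM}.

\begin{theorem}[Existence and Tightness]\label{thm:known}
Every market has a CE whose prices are componentwise lowest. A CE is the lowest one if and only if every nonempty set $G$ of goods with positive prices forms tight pairs with at least $|G|+1$ buyers.
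\end{theorem}

It is convenient to treat the two sides alike. We call both buyers and goods \emph{agents}, and the \emph{payoff} of a good is its price. Put $\phi_{ji}=\UF_i^j$ and $\phi_{ij}=\PF_i^j$. Thus $\phi_{ab}(x)$ is what remains for $b$ when her partner $a$ receives $x$, and $\phi_{ba}=\phi_{ab}^{-1}$. We write $z_a$ for the payoff of $a$ at the lowest CE, so that
\begin{equation}\label{eq:feas}
z_a\ge0,\qquad \phi_{ab}(z_a)\le z_b,
\end{equation}
with equality in the second relation on tight pairs. Exchanging the two sides turns the highest CE into the lowest, so our results apply to the highest CE as well.

\paragraph{Computation}
A \emph{step} is an oracle call that evaluates some $\phi_{ab}$, a comparison of two payoffs of one agent, or an arithmetic operation or comparison on auxiliary rationals with polynomially many bits. Randomized algorithms may also draw uniform numbers, which can be generated lazily bit by bit. The notation $\widetilde O$ hides powers of $\log n$.

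\section{Recursion vs.\ Iteration}\label{sec:idea}

Every CE satisfies
\begin{equation}\label{eq:naive}
z_a=\max\bigl(0,\max_b\phi_{ba}(z_b)\bigr).
\end{equation}
The recursion of \citet{AJM} has the same form, except that $z_b$ is taken from an extreme equilibrium of the market without $a$. That deletion is the source of the exponential cost. It cannot just be omitted, because a maximum does not count competitors.

\begin{example}\label{ex:two}
Two buyers have utility $1-x$ for a single good. Every price $x\in[0,1]$, with both utilities equal to $1-x$, solves \eqref{eq:naive}. Only $x=1$ is an equilibrium.
\end{example}

We replace the maximum by a sum. Agent $a$ keeps a weight $w_a(x)$ for every payoff $x$, and sets it inversely proportional to the total weight of the options that would give her $x$. The option of staying unmatched has large weight when $x<0$ and small weight when $x>0$. Goods receive slightly more than unit capacity, which selects the lowest CE. In Example~\ref{ex:two}, at a price in $(0,1)$, the weight of the good is roughly halved every two rounds until it is as small as the outside option. At a price above $1$ it becomes large. So it jumps at $1$.

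In general we do not wait for convergence. We start at an exact fixed point and change the outside options slowly, which keeps the iteration close to a fixed point at all times.

\section{Computation of Competitive Equilibria}\label{sec:main}

Let $C$ be a sufficiently large absolute constant, and put
\[
c=1+\frac1{3n},\qquad \theta=1+\frac1{128n},\qquad \rho=\theta^4,\qquad T=\lceil Cn^2\ln^2n\rceil,\qquad h=\rho^T .
\]
Then $\rho c\le2$ and $\ln h=\Theta(Cn\ln^2n)$. The \emph{capacity} $c_a$ is $1$ for a buyer and $c$ for a good. Let $\omega_a=2nc_a-\frac12$, which lies in $[1,3n]$.

\begin{definition}[Weights]
Let $\sigma_a=\sign$ for every agent. Starting from $w_a^0\equiv1/(2n)$, define
\begin{equation}\label{eq:iter}
w_a^t(x)=\frac{c_a}{\omega_a\rho^{-t\sigma_a(x)}+\sum_b w_b^{t-1}(\phi_{ab}(x))},\qquad t=1,\dots,T,
\end{equation}
where $b$ ranges over the side opposite to $a$.
\end{definition}

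Unrolling \eqref{eq:iter} shows that $w_a^t(x)$ depends only on the signs of finitely many compositions of the maps $\phi$, evaluated at $x$. We call $x$ \emph{generic} (for $a$ and $t$) if none of these numbers is zero. All but finitely many points are generic, and $w_a^t$ is a step function whose breakpoints are not generic.

\begin{theorem}[Iterative Equilibrium Characterization]\label{thm:char}
For every good $j$ and every generic $x$,
\[
w_j^T(x)\ge\sqrt h\quad\text{if }x>z_j,\qquad\qquad w_j^T(x)\le2/\sqrt h\quad\text{if }x<z_j .
\]
\end{theorem}

So the lowest equilibrium price of $j$ is the point where $w_j^T$ crosses $1$. This function may have exponentially many steps, but we can afford to get it wrong by a factor of $h^{1/4}$.

\begin{theorem}[Strongly Polynomial Algorithm]\label{thm:alg}
The lowest CE and a supporting matching can be computed exactly
\begin{enumerate}
\item[I.] by a deterministic algorithm in $\widetilde O(n^6)$ steps, and
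\item[II.] by a randomized algorithm that is always correct, in $\widetilde O(n^5)$ expected steps.
\end{enumerate}
If the utilities are piecewise linear with rational data, all numbers computed have size polynomial in the input.
\end{theorem}

In particular, the group strategyproof mechanism of \citet{AJM}, and their mechanism for ad auctions, can be run in strongly polynomial time.

The proofs rest on three lemmas. The first says that the chosen capacities leave room on both sides of the lowest CE.

\begin{lemma}[Slack]\label{lem:slack}
Let $(A,B)$ be either $(J,I)$ or $(I,J)$. There are numbers $y_{ab}\ge0$, for $a\in A$ and $b\in B$, that vanish off the tight pairs of the lowest CE and satisfy
\[
\sum_a y_{ab}=c_b\ \text{ whenever }z_b>0,\qquad \sum_b y_{ab}\le c_a/c\ \text{ for all }a.
\]
\end{lemma}

\begin{proof}
If $A=J$, take a supporting matching. If $A=I$, each good with a positive price must receive $c$, and each buyer can supply $1/c$. By Theorem~\ref{thm:known}, a nonempty set $G$ of such goods has at least $|G|+1\ge(1+1/n)|G|\ge c^2|G|$ tight neighbors. The claim follows from the max-flow min-cut theorem.
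\end{proof}

The next two lemmas allow other functions $\sigma_a$ in \eqref{eq:iter}.

\begin{lemma}[Near Balance]\label{lem:bal}
Let each $\sigma_a:\R\to[-1,1]$ be nondecreasing. Then each $w_a^t$ is nondecreasing, and it is continuous if all $\sigma_a$ are. Writing $w=w^T$, for all $a$ and $x$ we have
\begin{equation}\label{eq:bal}
\rho^{-1}c_a\ \le\ w_a(x)\Bigl(\omega_ah^{-\sigma_a(x)}+\sum_bw_b(\phi_{ab}(x))\Bigr)\ \le\ \rho c_a .
\end{equation}
\end{lemma}

\begin{proof}
Monotonicity and continuity follow by induction, as each $\phi_{ab}$ is continuous and decreasing. If every term of the denominator in \eqref{eq:iter} changes by a factor in $[\rho^{-1},\rho]$, so does the quotient. The choice of $\omega_a$ makes \eqref{eq:iter} valid also for $t=0$, with $w^{-1}=w^0$. By induction, $w_a^t(x)/w_a^{t-1}(x)\in[\rho^{-1},\rho]$ for all $t,a,x$. Now replace $w^{T-1}$ by $w^T$ in the equation defining $w^T$.
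\end{proof}

The last lemma is the heart of the argument. Near balance is a statement about single payoffs. Integrating it over all payoffs beyond the equilibrium gives a comparison between the two sides of the market.

\begin{lemma}[Separation]\label{lem:sep}
Let $(A,B)$ be either $(J,I)$ or $(I,J)$. Suppose that all the functions $\sigma$ are continuous and nondecreasing with values in $[-1,1]$, that $\sigma_a=1$ on $[0,\infty)$ for $a\in A$, and that $\sigma_b=-1$ on $(-\infty,0]$ for $b\in B$. Then $w_a^T(z_a)\ge\sqrt h$ for every $a\in A$.
\end{lemma}

\begin{proof}
Write $w=w^T$. Throughout, $a\in A$ and $b\in B$, and constants in $O(\cdot)$ are absolute. The outside option of $a$ has weight at most $3n/h$ on $[0,\infty)$. From \eqref{eq:iter} and \eqref{eq:bal},
\begin{equation}\label{eq:ends}
w_b\le 2/h\ \text{ on }(-\infty,0],\qquad h/(10n)\le w_a(+\infty)\le2h .
\end{equation}
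Define
\[
\lambda=\frac1{16n(2+\ln 2n)},\qquad \Sigma=\sum_{a}c_a\,w_a(z_a)^{-\lambda}.
\]

Divide the left inequality of \eqref{eq:bal} by $w_a^{1+\lambda}$ and integrate against $\lambda\,dw_a$ over $[z_a,\infty)$. All functions are continuous, bounded and monotone, so the usual rules for Stieltjes integrals apply. We get
\begin{multline}\label{eq:int}
\rho^{-1}c_a\bigl(w_a(z_a)^{-\lambda}-w_a(+\infty)^{-\lambda}\bigr)\\
\le\frac{\lambda}{1-\lambda}\Bigl(\frac{3n}{h}\,w_a(+\infty)^{1-\lambda}
+\sum_b\int_{z_a}^{\infty}w_b(\phi_{ab}(x))\,d\bigl(w_a^{1-\lambda}\bigr)(x)\Bigr).
\end{multline}
In each integral, integrate by parts, discard the negative boundary term at $z_a$, and substitute $v=\phi_{ab}(x)$. By \eqref{eq:feas}, $v\le z_b$ on the range of integration. So the integral is at most
\[
w_b(-\infty)\,w_a(+\infty)^{1-\lambda}+\int_{-\infty}^{z_b}w_a(\phi_{ba}(v))^{1-\lambda}\,dw_b(v).
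\]
By concavity and the right inequality of \eqref{eq:bal} for $b$,
\[
\sum_aw_a(\phi_{ba}(v))^{1-\lambda}\le n^\lambda\Bigl(\frac{\rho c_b}{w_b(v)}\Bigr)^{1-\lambda}\le n^\lambda\rho c_b\,w_b(v)^{\lambda-1}.
\]
Now sum \eqref{eq:int} over $a$. By \eqref{eq:ends}, the terms evaluated at $\pm\infty$ contribute $O(n^2h^{-\lambda})$ in total. Since $\lambda\int_{-\infty}^{z_b}w_b^{\lambda-1}dw_b\le w_b(z_b)^\lambda$, we obtain
\begin{equation}\label{eq:AB}
\Sigma\le\frac{\rho^2n^\lambda}{1-\lambda}\sum_bc_b\,w_b(z_b)^\lambda+O(n^2h^{-\lambda}).
\end{equation}

Next we bound the right side in terms of $\Sigma$. If $z_b=0$, then $w_b(z_b)\le2/h$. If $(a,b)$ is tight, then \eqref{eq:bal} gives $w_a(z_a)w_b(z_b)\le\rho c\le2$. Hence, with $y$ from Lemma~\ref{lem:slack},
\[
\sum_bc_b\,w_b(z_b)^\lambda\le2^\lambda\sum_{a,b}y_{ab}\,w_a(z_a)^{-\lambda}+O(nh^{-\lambda})\le\frac{2^\lambda}{c}\,\Sigma+O(nh^{-\lambda}).
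\]
Our parameters satisfy $\rho^2\le e^{1/(16n)}$, $(2n)^\lambda/(1-\lambda)\le e^{1/(16n)}$ and $c\ge e^{1/(4n)}$. Substituting into \eqref{eq:AB},
\[
\Sigma\le e^{-1/(8n)}\,\Sigma+O(n^2h^{-\lambda}),\qquad\text{so}\qquad\Sigma=O(n^3h^{-\lambda}).
\]
Finally, $\lambda\ln h=\Omega(C\ln n)$. For large $C$ this gives $w_a(z_a)^{-\lambda}\le\Sigma\le h^{-\lambda/2}$.
\end{proof}

We can now prove the main theorems.

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Fix a good $j$ and a generic $x$. Given sides $(A,B)$ and $\eta>0$, let $\sigma_a$ rise linearly from $-1$ to $1$ on $[-\eta,0]$ for $a\in A$, and let $\sigma_b$ do so on $[0,\eta]$ for $b\in B$. Since $x$ is generic, for small $\eta$ this change does not affect $w_j^T(x)$. So we may work with the modified weights, to which Lemma~\ref{lem:sep} applies.

If $x>z_j$, take $A=J$. Then $w_j^T(x)\ge w_j^T(z_j)\ge\sqrt h$.

If $x<z_j$, take $A=I$. When $z_j=0$ we have $w_j^T(x)\le2/h$ by \eqref{eq:ends}. Otherwise $j$ forms a tight pair with some buyer $i$, and \eqref{eq:bal} gives $w_j^T(x)\le w_j^T(z_j)\le2/w_i^T(z_i)\le2/\sqrt h$.
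\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
We prove part I here and part II in the appendix. Run \eqref{eq:iter}, but after each round, round every value down to an integer power of $\theta$. Call the resulting nondecreasing step functions $\tilde w_a^t$. We store each as a sorted list of breakpoints together with the values between them.

By induction, $\theta^{-t}\le\tilde w_a^t(x)/w_a^t(x)\le\theta^t$ at generic points. Since $\theta^T=h^{1/4}>2$, Theorem~\ref{thm:char} shows that $\tilde w_j^T>1$ to the right of $z_j$ and $\tilde w_j^T<1$ to its left. So $z_j$ is a stored breakpoint, and we output it.

All values lie between $\Omega(1/(nh))$ and $2h$. Each function therefore has $O(T)$ breakpoints, and the values have polynomially many bits. To update agent $a$, apply $\phi_{ba}$ to the breakpoints of each $\tilde w_b^{t-1}$, merge these $n$ lists and the point $0$, and sweep through them while maintaining the denominator. This takes $O(nT)$ oracle calls and $\widetilde O(nT)$ steps. Over all agents and rounds there are $O(n^2T^2)=O(n^6\log^4n)$ calls and $\widetilde O(n^6)$ steps.

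Every breakpoint is the image of $0$ under at most $T$ of the maps $\phi$. For piecewise linear utilities these act as affine maps determined by the input, which proves the last claim.
\end{proof}

\section{Buyers Who Demand Bundles}\label{sec:bundles}

\paragraph{Model}
There are now $n$ buyers and $m$ goods. Buyer $i$ has a family of feasible bundles that includes $\emptyset$. Her utility for a feasible bundle $S$ depends only on the prices of the goods in $S$, and is continuous and strictly decreasing in each of them. Let $D_i(\pv)$ be her set of best bundles at prices $\pv\in\R^J$. A CE is a vector $\pv\ge0$ with disjoint bundles $S_i\in D_i(\pv)$ that cover all goods with positive prices.

We assume that, given the other prices, there is a price $\tau_i^j(\pv^{-j})$ for good $j$ at which her best bundles with and without $j$ are equally good. It is unique and continuous in $\pv^{-j}$. Below it she always demands $j$, and above it she never does. An oracle call evaluates $\tau_i^j$, and we are given a number $L>0$ that exceeds all its values. For a unit demand buyer, $\tau_i^j(\pv^{-j})=\PF_i^j(\max(0,\max_{k\ne j}\UF_i^k(\pv^k)))$.

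Our condition on preferences is the following.
\begin{equation}\label{eq:S}
\text{If }S\in D_i(\pv),\ S'\in D_i(\qv)\text{ and }G=\{j:\pv^j<\qv^j\},\text{ then }|S\cap G|\ge|S'\cap G|. \tag{S}
\end{equation}
It follows from gross substitutes and the law of aggregate demand (Lemma~\ref{lem:gs} in the appendix gives the exact hypotheses). Taking $G=\{j\}$ shows that $\tau_i^j$ is nondecreasing.

\begin{theorem}[Bundles]\label{thm:bundles}
Suppose all buyers satisfy \eqref{eq:S}. For every $\beta\in(0,1)$, a randomized algorithm finds the exact prices of the lowest CE with probability at least $1-\beta$, in a number of steps polynomial in $n$, $m$ and $\log(1/\beta)$.
\end{theorem}

The law of aggregate demand cannot be dropped.

\begin{example}
Start from $[a_0,b_0]=[0,1]$, and let $[a_{k+1},b_{k+1}]$ be the second or the fourth fifth of $[a_k,b_k]$ according to a fair coin. The intervals shrink to a point $x^*$. Let $f$ be continuous, with $f(a_k)=a_k+5^{-k}/4$ and $f(b_k)=b_k-5^{-k}/4$, linear between consecutive such points, and constant outside $[0,1]$. Its slopes are $0$ and $2/3$, and its only fixed point is $x^*$.

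There are two goods and two buyers. The utilities of buyer 1 for $\emptyset,\{1\},\{2\},\{1,2\}$ are
\[
0,\qquad \tfrac34-\pv^1,\qquad 3-\pv^2,\qquad 3-\pv^2+f(\pv^2)-\pv^1 .
\]
Buyer 2 is the same with the goods exchanged. Then $\tau_1^1=f(\pv^2)$ and $\tau_1^2=3$, and symmetrically for buyer 2, so gross substitutes holds. Every CE has $\pv^1\ge f(\pv^2)$ and $\pv^2\ge f(\pv^1)$, and the lowest CE is $(x^*,x^*)$. An evaluation of $f$ away from $x^*$ depends on finitely many coins, and given these coins $x^*$ has no atoms. So an algorithm that makes finitely many calls outputs $x^*$ with probability zero.
\end{example}

As in Section~\ref{sec:main}, the analysis passes through a continuous version of the market. Let $U$ be uniform on $[0,1]^J$. For $\eta>0$ let $d_\eta^j(\pv)$ be the expected number of buyers who demand $j$ at prices $\pv+\eta U$, where ties have probability zero. The map $d_\eta$ is continuous, and using the same $U$ at $\pv$ and $\qv$ shows that
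\begin{equation}\label{eq:Seta}
\sum_{j:\,\pv^j<\qv^j}\bigl(d_\eta^j(\pv)-d_\eta^j(\qv)\bigr)\ge0 .
\end{equation}
The next lemma, proved in the appendix, takes the place of Lemma~\ref{lem:slack}.

\begin{lemma}[Excess Supply]\label{lem:supply}
Under \eqref{eq:S} there is a lowest CE price vector $\qv$. For $0<\alpha<1/m$ and $\eta>0$ there is $\qv_{\eta,\alpha}\in[0,L]^J$ such that $d_\eta^j(\qv_{\eta,\alpha})\le1+\alpha$ for all $j$, with equality when $\qv_{\eta,\alpha}^j>0$. For fixed $\alpha$, $\qv_{\eta,\alpha}\to\qv$ as $\eta\to0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:bundles}]
Put $\epsilon=1/(4m)$, $R=8m^2(n+2)+3$, $\kappa=\epsilon/(2R)$ and $\gamma=1/(n+1)$.

\emph{A contraction.} A \emph{profile} $\psi$ assigns to each good a bounded nondecreasing function $\psi^j$ on $[0,L]$. We identify functions that agree almost everywhere, and use the essential supremum norm. The \emph{price at level $t$}, denoted $\pi^j(t)$, is the length of $\{x:\psi^j(x)<t\}$. With $\xi$ uniform on $[0,1]^J$, define
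\begin{align*}
Z^j(x,t)&=\sum_i\Pr\Bigl[x<\tau_i^j\bigl((\pi^k(t-\xi^j+\xi^k))_{k\ne j}\bigr)\Bigr],\\
F(\psi)^j(x)&=\psi^j(x)+\gamma\bigl(1+2\epsilon-\kappa\psi^j(x)-Z^j(x,\psi^j(x))\bigr).
\end{align*}
The function $Z^j$ is nonincreasing in $x$ and in $\psi$, and nondecreasing in $t$. Averaging over $\xi^j$ makes it $n$-Lipschitz in $t$. As $\gamma(\kappa+n)\le1$, the map $F$ sends profiles to profiles and preserves their order. Also $F(\psi+s)=F(\psi)+(1-\gamma\kappa)s$ for every constant $s$. Hence $F$ is a contraction with factor $1-\gamma\kappa$. Its fixed point $\psi_*$ has norm at most $(n+2)/\kappa$. We claim that, almost everywhere,
\begin{equation}\label{eq:jump}
\psi_*^j\le-1\ \text{ on }[0,\qv^j),\qquad \psi_*^j\ge1\ \text{ on }(\qv^j,L].
\end{equation}

\emph{The continuous case.} Replace $Z^j$ by
\[
Z_\eta^j(x,t)=\E\,d_\eta^j\bigl(x,(\pi^k(t-\xi^j+\xi^k))_{k\ne j}\bigr).
\]
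This has the same properties and is also continuous in $x$. Let $\psi_\eta$ be the corresponding fixed point, and let $\pi$ refer to it. We may take $\psi_\eta^j(x)$ to be the unique solution $t$ of $\kappa t+Z_\eta^j(x,t)=1+2\epsilon$, so it is continuous in $x$. Note that $\psi_\eta^j(L)>R$. For $|s|\le R$ we therefore have $\psi_\eta^j(\pi^j(s))\ge s$, with equality if $\pi^j(s)>0$. It follows that
\begin{equation}\label{eq:clear}
Z_\eta^j(\pi^j(s),s)\le1+\tfrac52\epsilon,\qquad\text{and}\qquad Z_\eta^j(\pi^j(s),s)\ge1+\tfrac32\epsilon\ \text{ if }\pi^j(s)>0 .
\end{equation}

Let $\Pv=(\pi^k(t+\xi^k))_{k\in J}$. By \eqref{eq:Seta} and Lemma~\ref{lem:supply}, for all $t$ and $\xi$,
\[
\sum_{j:\,\Pv^j>\qv_{\eta,\epsilon}^j}\bigl(d_\eta^j(\Pv)-1-\epsilon\bigr)\le0,\qquad
\sum_{j:\,\Pv^j<\qv_{\eta,3\epsilon}^j}\bigl(1+3\epsilon-d_\eta^j(\Pv)\bigr)\le0 .
\]
Integrate the first inequality over $t\in[-R,R-1]$ and average over $\xi$. In the term of good $j$, substitute $s=t+\xi^j$. The range of $s$ consists of $[-R+1,R-1]$ and a set of length one, on which the integrand has absolute value at most $n+2$. Thus
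\[
\sum_j\int_{-R+1}^{R-1}\mathbf 1\bigl[\pi^j(s)>\qv_{\eta,\epsilon}^j\bigr]\,\bigl(Z_\eta^j(\pi^j(s),s)-1-\epsilon\bigr)\,ds\le m(n+2).
\]
By \eqref{eq:clear} the last factor is at least $\epsilon/2$ wherever the indicator is one. So each indicator is one on a set of length at most $2m(n+2)/\epsilon=R-3$. Since $\pi^j$ is nondecreasing, this forces $\pi^j(1)\le\qv_{\eta,\epsilon}^j$. The second inequality gives $\pi^j(-1)\ge\qv_{\eta,3\epsilon}^j$ in the same way. Hence $\psi_\eta^j\ge1$ to the right of $\qv^j_{\eta,\epsilon}$, and $\psi_\eta^j\le-1$ to the left of $\qv^j_{\eta,3\epsilon}$.

\emph{Passing to the limit.} By Helly's selection theorem, $\psi_\eta$ converges pointwise to a profile $\psi$ along some sequence $\eta\to0$. By Lemma~\ref{lem:supply}, $\psi$ satisfies \eqref{eq:jump}. The prices of $\psi_\eta$ converge to those of $\psi$ at all but countably many levels. Moreover, there are only countably many $x$ for which some set $\{(s^k)_{k\ne j}:\tau_i^j((\pi^k(s^k))_{k\ne j})=x\}$ has positive measure, where $\pi$ now refers to $\psi$. For any other $x$, continuity of $\tau_i^j$ and the Lipschitz bound in $t$ give $Z_\eta^j(x,\psi_\eta^j(x))\to Z^j(x,\psi^j(x))$. So $\psi$ is a fixed point of $F$. Thus $\psi=\psi_*$, which proves \eqref{eq:jump}.

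\emph{The algorithm.} Let $\zeta=\gamma\kappa/8$. Starting from zero, we maintain a profile $\psi$ of step functions with values in $\zeta\mathbb Z$. The price at any level is then a stored breakpoint, $0$ or $L$. For each good $j$ and each value $t$ taken by $\psi^j$, estimate $Z^j(\cdot,t)$ by sampling $\xi$ and calling the oracles. By the Dvoretzky--Kiefer--Wolfowitz inequality, polynomially many samples make the error at most $\zeta$ uniformly in $x$, except with any prescribed probability $\beta/\mathrm{poly}(n,m)$.

This gives step functions within $\zeta$ of $F(\psi)$. Replace them by their running maxima, which does not increase the error because $F(\psi)^j$ is nondecreasing, and round to $\zeta\mathbb Z$. The values stay $O(n/\kappa)$ in absolute value, so there are polynomially many steps in each function. The accumulated error is at most $2\zeta/(\gamma\kappa)=1/4$. After $O((\gamma\kappa)^{-1}\log(n/\kappa))$ iterations we have $\|\psi-\psi_*\|<1$, with probability at least $1-\beta$. By \eqref{eq:jump}, the prices at level $0$ are then exactly $\qv$.
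\end{proof}

\section{Application to Rent Division}\label{sec:rent}

\paragraph{Model}
There are $n$ agents and $n$ rooms. The utilities $\UF_i^j$ are continuous, strictly decreasing and piecewise linear, and are given by rational data. A rent vector is \emph{envy-free} if some perfect matching gives every agent one of her best rooms. There is no outside option.

\begin{theorem}
For every rational $r$, the least envy-free vector $\pv(r)$ with all rents at least $r$ can be computed in strongly polynomial time. For every rational $K$, an envy-free vector with total rent exactly $K$ can be computed in polynomial time.
\end{theorem}

\begin{proof}
Measure prices from $r$, and add a constant to all utilities so that they are positive at rent $r$. In a CE nobody is unmatched, since an unmatched agent would prefer an unsold room. Define $\pv(r)$ to be the lowest CE, which is therefore envy-free. Call a nonempty set $G$ of rooms \emph{crowded} if at least $|G|+1$ agents have a best room in $G$. By Theorem~\ref{thm:known}, every nonempty set of rooms with rents above $r$ is crowded at $\pv(r)$.

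If $\pv$ is envy-free and $\qv$ is any rent vector, then $G=\{j:\pv^j<\qv^j\}$ is not crowded at $\qv$. Otherwise $|G|+1$ agents would have all their best rooms at $\pv$ inside $G$. Taking $\qv=\pv(r)$ shows that $\pv(r)$ is least, and Theorem~\ref{thm:alg} gives the first claim.

The map $\pv(\cdot)$ is nondecreasing. It is left continuous because the envy-free vectors form a closed set. If $G=\{j:\pv^j(r)<\pv^j(r+)\}$ were nonempty, it would be crowded at $\pv(r')$ for $r'$ slightly above $r$. It would then be crowded at $\pv(r+)$, contradicting the previous paragraph. So $\pv(\cdot)$ is continuous.

Each connected component of the tight pairs has equally many agents and rooms, so it contains a room with rent $r$. Thus $\pv^j(r)$ is a continuous selection from the compositions of at most $2n$ utility functions and inverses, evaluated at $r$. Its slopes therefore lie between $2^{-s}$ and $2^{s}$, for some $s$ polynomial in the input size. For any polynomial $k$, bisection on $r$ now finds in polynomial time an envy-free vector whose total is within $2^{-k}$ of $K$.

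Fix the matching of this vector, and for each utility function a closed linear piece containing the rent. The envy-free vectors with these data form a polyhedron whose description has polynomial size, independent of $k$. Their totals form a closed interval whose finite endpoints are rationals of polynomial size. For a large enough polynomial $k$, this interval contains $K$, and linear programming finds the required vector.
\end{proof}

\appendix
\section{Other Results and Omitted Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:alg}, part II]
We replace rounding by unbiased sampling. Fix a round $t$ and an agent $a$. Let $f_b(x)=\tilde w_b^{t-1}(\phi_{ab}(x))$ and $f=\sum_bf_b$. We construct a random nonincreasing step function $\tilde f$, and set $\tilde w_a^t(x)=c_a/(\omega_a\rho^{-t\sign x}+\tilde f(x))$. We will have $|\tilde f-f|\le f/10$, so all weights again lie between $\Omega(1/(nh))$ and $2h$.

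\emph{Sampling.} Round each $\tilde w_b^{t-1}$ down to a power of two, map the $O(\log h)$ remaining breakpoints by $\phi_{ba}$, and add. This gives a nonincreasing $\hat f$ with $\hat f\le f\le2\hat f$. At generic points, $f_b(x)=\nu_b((x,+\infty])$ for a finitely supported measure $\nu_b$. Give an atom at $v$ the \emph{scale} $s=\lfloor\log_2\hat f(v-)\rfloor$. There are $O(\log h)$ scales. The atoms of $\nu_b$ of one scale are consecutive, and we locate them by applying $\phi_{ab}$ to the points where the scale changes. Evaluating $f$ just to the left of all atoms of scale $s$ shows that their total mass, over all $b$, is at most $2^{s+2}$.

For each $b$ and $s$, lay these atoms end to end in order of position, as intervals whose lengths are their masses. Place marks at spacing $q_s=2^s/(20n)$, with an independent uniform offset. Give each atom mass $q_s$ for each mark it receives. The new masses define $\tilde f$.

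There are $O(n)$ marks per scale. Marked atoms are found by binary search, and only they need to be mapped by $\phi_{ba}$. So an update takes $\widetilde O(n\log h)=\widetilde O(n^2)$ steps, and the whole run takes $\widetilde O(n^5)$ steps.

\emph{Error.} Fix a generic $x$ and condition on the earlier rounds. Each pair $(b,s)$ contributes to $\tilde f(x)-f(x)$ an independent error with mean zero and absolute value at most $q_s$. Only scales with $2^s\le f(x)$ contribute. So the relative error $e$ of the denominator satisfies
\[
\E e=0,\qquad |e|\le\frac1{10},\qquad \E e^2\le\frac1{300n},\qquad\text{and hence}\qquad \E\frac1{1+e}\le\theta .
\]
Let $\mu_t$ be the supremum of $\E[(\tilde w_a^t(x)/w_a^t(x))^{\pm1}]$ over both signs, all agents and all generic $x$. The ratio of the denominator before sampling to the exact denominator is a convex combination, with deterministic coefficients, of $1$ and of ratios $\tilde w_b^{t-1}/w_b^{t-1}$. By linearity for one sign, and convexity of $1/x$ for the other, $\mu_t\le\theta\mu_{t-1}$. Thus $\mu_T\le h^{1/4}$.

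For each good $j$, fix generic points $x^-<z_j<x^+$ such that every point between them, except possibly $z_j$, is generic. By Theorem~\ref{thm:char} and Markov's inequality, $\tilde w_j^T(x^-)<1<\tilde w_j^T(x^+)$ except with probability $3h^{-1/4}$. In that case the crossing is at $z_j$, because breakpoints are not generic.

Finally, we test the output using Theorem~\ref{thm:known}. We check that it is a CE and that, for each good $j$ with a positive price, the goods with positive prices and a second copy of $j$ can be matched along tight pairs. If the test fails, we run the algorithm of part I. This happens with probability at most $3nh^{-1/4}$, so the expected number of steps is $\widetilde O(n^5)$.
\end{proof}

Call a price vector \emph{regular} for a buyer if she demands a single bundle $d(\pv)$ there. Regular vectors form an open dense set on which $d$ is locally constant. \citet{Sch} shows that the hypotheses of the next lemma follow from the usual forms of gross substitutes and the law of aggregate demand for multi-valued demand.

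\begin{lemma}[Substitutes]\label{lem:gs}
Suppose that for regular $\pv\le\qv$ we have $d(\pv)\cap\{j:\pv^j=\qv^j\}\subseteq d(\qv)$ and $|d(\qv)|\le|d(\pv)|$. Suppose also that every bundle demanded at a price vector is the only bundle demanded at some arbitrarily close vectors. Then \eqref{eq:S} holds.
\end{lemma}

\begin{proof}
First let $\pv,\qv$ be regular, with $\pv\le\qv$ on a set $G$ and $\pv\ge\qv$ off $G$. After a small perturbation, $\rv=\min(\pv,\qv)$ is regular too. Comparing $\rv$ with $\qv$ gives $|d(\rv)\cap G|\ge|d(\qv)\cap G|$. Comparing $\rv$ with $\pv$ gives $d(\rv)\cap G\subseteq d(\pv)$. So $|d(\pv)\cap G|\ge|d(\qv)\cap G|$.

Now let $\pv,\qv,S,S',G$ be as in \eqref{eq:S}. Choose $\rv$ equal to $\qv$ off $G$ and strictly between $\pv$ and $\qv$ on $G$, so that all bundles demanded at $\rv$ agree on $G$. This is possible because two bundles that differ on $G$ tie only for a null set of prices on $G$. Take regular $\pv',\qv'$ close to $\pv,\qv$ with demands $S,S'$. Take regular $\rv',\rv''$ close to $\rv$ with $\rv'\le\pv'$ and $\rv''\ge\qv'$ off $G$. Both $d(\rv')$ and $d(\rv'')$ are demanded at $\rv$, so the first paragraph gives
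\[
|S\cap G|\ge|d(\rv')\cap G|=|d(\rv'')\cap G|\ge|S'\cap G|. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:supply}]
Apply Brouwer's theorem to $\pv\mapsto\pv+d_\eta(\pv)-(1+\alpha)\mathbf 1$, clipped to $[0,L]^J$. Nobody demands a good at price $L$, so a fixed point has the properties required of $\qv_{\eta,\alpha}$.

Identify bundles with their indicator vectors, and put $Q(\pv)=\sum_i\conv D_i(\pv)$. Call $\pv\ge0$ an \emph{$\alpha$-equilibrium} if some $y\in Q(\pv)$ has $y^j\le1+\alpha$ for all $j$, with equality when $\pv^j>0$. Every CE is a $0$-equilibrium. Small price changes create no new demanded bundles, so every limit point of $\qv_{\eta,\alpha}$ as $\eta\to0$ is an $\alpha$-equilibrium.

Let $\pv$ be an $\alpha$-equilibrium with $0\le\alpha<1/m$, and let $\qv$ be an $\alpha'$-equilibrium with $\alpha'>0$. Suppose $G=\{j:\pv^j<\qv^j\}$ is nonempty, and write $y(G)=\sum_{j\in G}y^j$. The minimum of $y(G)$ over $Q(\pv)$ is an integer less than $|G|+1$. The maximum of $y(G)$ over $Q(\qv)$ exceeds $|G|$. This contradicts \eqref{eq:S}, so $\qv\le\pv$. Consequently all $\alpha$-equilibria with $0<\alpha<1/m$ equal one vector $\qv$, which lies below every CE. It remains to show that $\qv$ is a CE.

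We use the following facts about generalized polymatroids \citep{FT88,Fuj}. An integral polytope whose edges are parallel to vectors $e_j$ or $e_j-e_k$ is an integral generalized polymatroid. A sum of these is again one, and its integer points are sums of integer points of the summands. Such a polytope $Q$ has an integer point in an integral box $[\ell,u]$ if $\min_Qy(G)\le u(G)$ and $\max_Qy(G)\ge\ell(G)$ for all $G$.

Fix a buyer $i$ and a weight vector with distinct nonzero entries. Starting from $\qv$, lower the prices of the goods with positive weight one at a time, in decreasing order of weight. Then raise the prices of the other goods one at a time, in increasing order of weight. Make each change so small that no new bundle is demanded. By \eqref{eq:S}, a bundle demanded at the end has the largest intersection, among bundles in $D_i(\qv)$, with each successive set of lowered goods. It also has the smallest intersection with each successive set of raised goods. So it is optimal for every weight vector with the same signs and order. Thus the optimal vertex of $\conv D_i(\qv)$ can change only when a weight crosses zero or two weights cross. Its edges are therefore parallel to vectors $e_j$ or $e_j-e_k$.

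Now take $Q=Q(\qv)$, $u=\mathbf 1$, and $\ell$ the indicator of the goods with positive prices. Since $\qv$ is an $\alpha$-equilibrium with $0<\alpha<1/m$, we have $\max_Qy(G)\ge\ell(G)$ and $\min_Qy(G)<|G|+1$. The minimum is an integer, so it is at most $u(G)$. An integer point of $Q$ in the box decomposes into demanded bundles, and these form a CE at $\qv$.
\end{proof}

\end{document}
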